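\documentclass[11pt,reqno]{amsproc}

\title[Exponential gradient growth without boundary]{Exponential growth of the vorticity gradient for smooth Euler flows without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{times}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\bo}{\bar\omega}
\newcommand{\bu}{\bar u}
\newcommand{\bp}{\bar\psi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
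\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We construct a solution of the two-dimensional Euler equations on the flat cylinder, with smooth and exponentially decaying initial data, whose vorticity gradient grows exponentially for all positive times. In the plane, we show that for generic smooth data of finite energy the gradient exceeds any prescribed subexponential function along a sequence of times. To our knowledge, the best previous infinite-time lower bounds for smooth data without a boundary were superlinear. The growth takes place at the front stagnation point of a traveling vortex pair. On the cylinder, a weak incoming stream makes the pair shed fluid forever, and this keeps the stretched vorticity from ever returning.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The Lagrangian and Eulerian descriptions of an ideal fluid can have very different regularity. Constantin, Vicol and Wu~\cite{CVW} proved that particle paths are analytic in time for a large family of inviscid incompressible models, as long as the velocity is $C^{1,\gamma}$. Their estimates deteriorate in time only through the chord-arc constant of the flow. This leaves the question of how fast that constant, and the Eulerian norms it controls, can actually grow. Finite time singularities from smooth data have recently been announced for two of their models, the 3D Euler equations~\cite{OpenAI,ABC} and the porous medium equation~\cite{Zheng}. This paper concerns the model whose solutions are known to be global, the 2D Euler equations
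\begin{equation}
\pa_t\omega+u\cdot\na\omega=0,\qquad u=\na^\perp\Delta^{-1}\omega,\qquad \na^\perp=(-\pa_2,\pa_1).
\label{eq:euler}
\end{equation}

The paths $X(t,a)$ of $u$ satisfy the chord-arc inequalities
\[
\lambda(t)^{-1}\le\frac{|X(t,a)-X(t,b)|}{|a-b|}\le\lambda(t),\qquad
\lambda(t)=\exp\int_0^t\|\na u(s)\|_{L^\infty}ds .
\]
Since $\omega$ is constant along paths, $\|\na\omega(t)\|_{L^\infty}\le\lambda(t)\|\na\omega_0\|_{L^\infty}$. The bound $\lambda(t)\le\exp(Ce^{Ct})$ goes back to Wolibner and H\"older~\cite{Wolibner,Holder}. In the presence of a boundary it is attained by the vorticity gradient, as shown by Kiselev and \v Sver\'ak~\cite{KS} in the disc and by Zlato\v s~\cite{Zlatos25} in the half-plane.

Much less is known without a boundary. Linear growth occurs near various stable flows~\cite{CJ,DEJ}, and Alazard and Said~\cite{AS} proved that unbounded growth is generic in Sobolev spaces. Denisov obtained superlinear growth on the torus~\cite{Denisov09}, and double exponential growth on finite time intervals, with data depending on the interval~\cite{Denisov15}. Jeong, Yao and Zhou~\cite{JYZ} obtained superlinear growth on the torus and in the plane. Zlato\v s~\cite{Zlatos15} proved exponential growth of the gradient on the torus for vorticities which are $C^{1,\gamma}$ but not $C^2$, and of the Hessian for smooth ones. We know of no earlier smooth, finite energy solution without boundary whose vorticity gradient is shown to grow exponentially. We construct one on the flat cylinder $\CC=\RR\times(\RR/2\pi\ZZ)$.

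\begin{theorem}[\bf Exponential growth on the cylinder]
\label{thm:main}
There exist $c>0$ and $\omega_0\in C^\infty(\CC)$, with zero integral and with all derivatives decaying exponentially as $|x_1|\to\infty$, such that the solution of \eqref{eq:euler} satisfies
\[
\|\na\omega(t)\|_{L^\infty}\ge c\,e^{ct},\qquad [\omega(t)]_{C^\gamma}\ge c\,e^{c\gamma t}
\]
for all $t\ge0$ and all $\gamma\in(0,1)$.
\end{theorem}

In the plane we come arbitrarily close to the exponential rate, and do so for generic data. Let $\mathcal X$ be the Fr\'echet space of vorticities which belong to $W^{k,1}(\RR^2)$ for every $k$ and whose velocity is in $L^2(\RR^2)$.

\begin{theorem}[\bf Generic nearly exponential growth in the plane]
\label{thm:plane}
Let $\varrho(t)=o(t)$ as $t\to\infty$. For all $\omega_0$ in a dense $G_\delta$ subset of $\mathcal X$,
\[
\limsup_{t\to\infty}e^{-\varrho(t)}\|\na\omega(t)\|_{L^\infty}=\infty .
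\]
\end{theorem}

The growth in Theorem~\ref{thm:plane} is produced by ever weaker and more distant vortex pairs, while in Theorem~\ref{thm:main} a single pair acts forever. We do not obtain a fixed exponential rate for finite energy flows in the plane or on the torus, and we do not settle whether the double exponential rate can occur without a boundary.

Any steady flow with a hyperbolic stagnation point separates paths exponentially fast. The problem is to make the vorticity feel this separation for all time. A perturbation of amplitude $\eps$ with structure down to the scale $e^{-t}$ can change $\na u$ by $\eps t$, so it may destroy the hyperbolicity after a time $1/\eps$. Odd symmetry in both variables gives this change a good sign, but it forces a smooth vorticity to look like $x_1x_2$, which the hyperbolic flow leaves invariant. We use an open flow instead. We place a small spot of vorticity at the front stagnation point of a traveling vortex pair. The spot is drawn out into a filament, which passes around the pair and is left behind. On the cylinder the influence of this wake decays exponentially. Two things could bring vorticity back to the stagnation point, and both have to be excluded.

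First, the vortex cores could shed filaments of their own. We prevent this by solving for the cores backward from $t=\infty$, so that they converge to the traveling pair, while all the other vorticity is solved for forward in time. Constructions from infinite time are familiar from scattering theory, and were used for vortex pairs in~\cite{DDMP}. Ours is of Lyapunov--Perron type (cf.~\cite{LZ}) and does not require the pair to be stable.

Second, the perturbation splits the separatrices which enclose the pair, so that part of the filament could be trapped inside. This effect is measured by a Melnikov integral, as in the study of passive transport by a vortex pair in~\cite{RLW}. The main idea of the proof is to add a weak stream of vorticity, arriving from infinity, which gives this integral a fixed sign at all times. The pair then loses fluid continually, and the whole filament escapes. The sign comes from a logarithmic divergence at the stagnation points, which dominates the unknown response of the cores.

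Section~\ref{sec:pair} describes the traveling pair and its linearization, and Section~\ref{sec:cores} solves the problem for the cores. Theorems~\ref{thm:main} and~\ref{thm:plane} are proved in Sections~\ref{sec:cylinder} and~\ref{sec:plane}. Appendix~\ref{sec:appendix} constructs the pair.

\section{The traveling vortex pair}
\label{sec:pair}

\subsection{The Biot--Savart law}
In the plane let $G=\frac1{2\pi}\log|x|$ and $K=\na^\perp G$. On $\CC$ let
\[
G(x)=\frac1{4\pi}\log(\cosh x_1-\cos x_2),\qquad K=\na^\perp G+\frac1{4\pi}e_2 .
\]
The constant in $K$ has no effect on vorticities of zero integral. It is chosen so that
\[
|K(x)|\le C(1+|x|^{-1})\min\{1,e^{x_1}\},\qquad |\na K(x)|\le C|x|^{-2},
\]
where we take $|x_2|\le\pi$. Consequently
\begin{gather}
\|K*q\|_{L^\infty}\le C\big(\|q\|_{L^1}+\|q\|_{L^1}^{1/2}\|q\|_{L^\infty}^{1/2}\big),
\label{eq:K1}\\
|q|\le e^{\theta x_1}\quad\Longrightarrow\quad |K*q|\le C_\theta e^{\theta x_1}\qquad(0<\theta<1).
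\label{eq:K2}
\end{gather}
We work in a moving frame, with the equation
\begin{equation}
\pa_t\omega+(e_1+K*\omega)\cdot\na\omega=0 .
\label{eq:frame}
\end{equation}
If $\omega$ solves \eqref{eq:frame} and has zero integral, then $\omega(t,x+te_1)$ solves \eqref{eq:euler}.

We use Yudovich's theorem~\cite{Yudovich} in the following form. Let $b$ be a continuous, bounded, divergence free field, uniformly Lipschitz in $x$. For $q_0\in L^1\cap L^\infty$, the equation $\pa_tq+(b+K*q)\cdot\na q=0$ has a unique solution transported by the area preserving flow of $b+K*q$. On bounded time intervals, $K*q$ depends continuously on $b$ in the supremum norm. The Lagrangian proof in~\cite[Chapter 2]{MP} uses only the kernel bounds above, and is unaffected by $b$.

A vector field is called \emph{harmonic} if its divergence and curl vanish.

\subsection{The steady flow}
The following proposition holds both on $\CC$ and on $\RR^2$. Its proof is in Appendix~\ref{sec:appendix}.

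\begin{proposition}
\label{prop:pair}
There is $\bo\in C_c^\infty$, even in $x_1$ and odd in $x_2$, such that
\[
\bp=G*\bo-x_2,\qquad \bu=\na^\perp\bp=e_1+K*\bo
\]
satisfy $\bu\cdot\na\bo=0$ and have the following properties.
\begin{enumerate}
\item The support of $\na\bo$ lies in the interior of a set $D$, which is the union of a closed annulus filled by nonconstant periodic orbits of $\bu$ and its reflection in the axis $\{x_2=0\}$. Both $D$ and $\supp\bo$ lie in a bounded open set $U\subset\{|x_1|<1\}$ on which $|\bp|\ge1$.
\item The field $\bu$ vanishes at two points $P_\pm=(\pm x_*,0)$, with $\na\bu(P_\pm)=\pm\diag(\Lambda,-\Lambda)$ and $x_*,\Lambda>0$. Moreover $\bu_1(x_1,0)>0$ for $|x_1|>x_*$.
\item There is an orbit $\Gamma_0(s)$ of $\bu$ lying above the axis, with $\Gamma_0(\pm\infty)=P_\pm$ and $\Gamma_0(0)\in\{x_1=0\}$.
\end{enumerate}
\end{proposition}

The orbit $\Gamma_0$ lies in $\{\bp=0\}$, is symmetric about $\{x_1=0\}$, and is vertical at $P_\pm$. Its height above the axis and its distance to $\{P_-,P_+\}$ are both comparable to $e^{-\Lambda|s|}$. By oddness, the functions
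\[
\xi=-\bp/x_2,\qquad \alpha=\bu_2/x_2
\]
are smooth across the axis, with $\xi(P_\pm)=0$, $\na\xi(P_\pm)=\pm\Lambda e_1$ and $\alpha(P_\pm)=\mp\Lambda$. Since $\bu\cdot\na\bp=0$, any path of a perturbed field $\bu+v$ obeys
\begin{equation}
\dot x_2=\alpha x_2+v_2,\qquad \dot\xi=-\alpha\xi+v\cdot\na\xi,\qquad \frac{d}{dt}\bp=v\cdot\na\bp .
\label{eq:paths}
\end{equation}

\subsection{The linearized operator}
Let $E$ be the closure of $C_c^\infty(\operatorname{int}D)$ in $C^{1/2}$, and let $\bar X_t$ be the flow of $\bu$. In action-angle variables on $D$ this flow is a shear, so its derivatives of each order grow at most polynomially in $t$. Thus $e^{tL_0}f=f\circ\bar X_{-t}$ is a strongly continuous, polynomially bounded group on $E$, and the spectrum of $e^{L_0}$ lies on the unit circle.

Since $\|K*f\|_{C^{3/2}}\le C\|f\|_E$, the operator $Bf=-(K*f)\cdot\na\bo$ is compact on $E$. Set $L=L_0+B$. By Duhamel's formula $e^L-e^{L_0}$ is compact. As $e^L$ is invertible, the analytic Fredholm theorem shows that its spectrum is discrete in the open unit disc. We fix, once and for all, a number
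\begin{equation}
0<\beta<\tfrac1{20}\min\{\Lambda,1\}
\label{eq:beta}
\end{equation}
such that $e^L$ has no spectrum on the circle of radius $e^{-\beta}$. In particular $L+\beta$ is invertible. We write
\[
\|f\|_\beta=\sup_{t\ge0}e^{\beta t}\|f(t)\|_E .
\]

\section{Solving for the cores from infinite time}
\label{sec:cores}

In this section the vorticity outside the cores enters only through the velocity $W$ which it induces on $U$. This velocity is allowed to depend on the cores in an arbitrary continuous way. Spaces of functions of $t\in[0,\infty)$ carry the topology of locally uniform convergence. The domain is either $\CC$ or $\RR^2$.

\begin{theorem}
\label{thm:cores}
There is a constant $A$ with the following property. Let $w_*$ be a bounded harmonic field on $U$, let $0<\delta\le1$, and let $\sigma>0$ be small enough in terms of $w_*$ and $\delta$. Put
\begin{equation}
k_*=(L+\beta)^{-1}(w_*\cdot\na\bo),\qquad
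\cS=\big\{f\in C([0,\infty);E):\ \|f-\sigma e^{-\beta t}k_*\|_\beta\le A\delta\sigma\big\}.
\label{eq:S}
\end{equation}
Let $W\colon\cS\to C([0,\infty);L^\infty(U))$ be a continuous map such that $W[f](t)$ is harmonic and
\begin{equation}
\|W[f](t)-\sigma e^{-\beta t}w_*\|_{L^\infty(U)}\le\delta\sigma e^{-\beta t}
\label{eq:W}
\end{equation}
for all $f\in\cS$ and $t\ge0$. Then there is $f\in\cS$, of zero integral, with
\begin{equation}
\pa_tf+(\bu+K*f+W[f])\cdot\na(\bo+f)=0 .
\label{eq:core}
\end{equation}
Moreover $\|f(t)\|_{C^n}\le C_ne^{-\beta t}$ for every $n$, with $C_n$ independent of the map $W$.
\end{theorem}

\subsection{Preliminaries}
Let $\Pi_-$ and $\Pi_+$ be the spectral projections of $e^L$ for the regions inside and outside the circle of radius $e^{-\beta}$. They commute with $e^{tL}$, and for some $\nu>0$
\[
\|e^{tL}\Pi_-\|\le Ce^{-(\beta+\nu)t},\qquad \|e^{-tL}\Pi_+\|\le Ce^{(\beta-\nu)t}\qquad(t\ge0).
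\]
Hence
\[
\GG b(t)=\int_0^te^{(t-s)L}\Pi_-b(s)\,ds-\int_t^\infty e^{(t-s)L}\Pi_+b(s)\,ds
\]
is a mild solution of $k'=Lk+b$, and $\|\GG b\|_\beta\le C\|b\|_\beta$.

For an exponentially decaying field $V$ on $D$, set
\[
\FF_0[V](t)=\int_0^\infty\big(V(t+s)\cdot\na\bo\big)\circ\bar X_s\,ds .
\]
Because $e^{tL_0}$ is polynomially bounded, $\FF_0[V]$ is the only exponentially decaying mild solution of
\begin{equation}
k'=L_0k-V\cdot\na\bo .
\label{eq:lin}
\end{equation}

\subsection{Transport from infinite time}
The next lemma provides the nonlinear counterpart of $\FF_0$.

\begin{lemma}
\label{lem:transport}
Let $V\in C([0,\infty);C^1(D))$ satisfy $\|V(t)\|_{C^1}\le\eta e^{-\beta t}$, with $\eta$ small. There is a function $\FF[V]$, supported in a fixed compact subset of $\operatorname{int}D$, such that $\bo+\FF[V]$ is transported by $\bu+V$, and
\begin{equation}
\|\FF[V](t)\|_{C^1}+\|\FF_0[V](t)\|_{C^1}\le C\eta e^{-\beta t},\qquad
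\|\FF[V]-\FF_0[V]\|_\beta\le C\eta^{3/2}.
\label{eq:F}
\end{equation}
On this set of fields, $\FF$ and $\FF_0$ are continuous with values in $C([0,\infty);E)$. If in addition $\|V(t)\|_{C^r}\le Ne^{-\beta t}$ for some $r>1$, then $\|\FF[V](t)\|_{C^r}\le C_{r,N}e^{-\beta t}$.
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty(\operatorname{int}D)$ equal to $1$ near $\supp\na\bo$. Let $X_{t',t}$ be the flow of $\bu+\zeta V$ from time $t$ to time $t'$. For fixed $t$, the maps $Y_s=\bar X_{-s}\circ X_{t+s,t}$ form the flow of the field
\[
V_s=(\na\bar X_s)^{-1}\,(\zeta V(t+s))\circ\bar X_s ,
\]
which is supported in $D$. The norm $\|V_s\|_{C^r}$ is at most $\|V(t+s)\|_{C^r}$ times a polynomial in $s$. In particular $\int_0^\infty\|V_s\|_{C^1}ds\le C\eta e^{-\beta t}$. Therefore $Y_s$ has a limit $Y_\infty$, and
\[
\|Y_\infty-\mathrm{id}\|_{C^1}\le C\eta e^{-\beta t},\qquad
\Big\|Y_\infty-\mathrm{id}-\int_0^\infty V_s\,ds\Big\|_{L^\infty}\le C\eta^2e^{-2\beta t}.
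\]
Under the additional assumption, Gronwall's inequality also gives $\|Y_\infty-\mathrm{id}\|_{C^r}\le C_{r,N}e^{-\beta t}$.

Define $\FF[V](t)=\bo\circ Y_\infty-\bo$. Since $\bo\circ\bar X_s=\bo$, we have
\[
\bo+\FF[V](t)=\lim_{t'\to\infty}\bo\circ X_{t',t},\qquad \FF_0[V](t)=\na\bo\cdot\int_0^\infty V_s\,ds .
\]
The first formula shows that $\bo+\FF[V]$ is transported by $\bu+\zeta V$. The function $\FF[V]$ is supported within $C\eta$ of $\supp\na\bo$, where $\zeta=1$, so the cutoff may be dropped. The $C^1$ and $C^r$ bounds follow from those for $Y_\infty$ and $V_s$. Taylor's formula gives $\|\FF[V]-\FF_0[V]\|_{L^\infty}\le C\eta^2e^{-2\beta t}$, and interpolation with the $C^1$ bound completes \eqref{eq:F}. Continuity follows from the continuous dependence of $Y_s$ on $V$, the uniform smallness of the tails in $s$, and the same interpolation.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:cores}}
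Let $f\in\cS$ and $V=K*f+W[f]$. Interior estimates for harmonic fields give $\|V(t)\|_{C^1(D)}\le C\sigma e^{-\beta t}$, with $C$ depending on $A$ and $w_*$. Set $R=\FF[V]-\FF_0[V]$ and
\[
\Phi f=R+\sigma e^{-\beta t}k_*-\GG\Big[\big(K*R+W[f]-\sigma e^{-\beta t}w_*\big)\cdot\na\bo\Big].
\]
By \eqref{eq:W},
\[
\|\Phi f-\sigma e^{-\beta t}k_*\|_\beta\le C_0\big(\delta\sigma+\|R\|_\beta\big),
\]
where $C_0$ depends only on the pair and on $\beta$. Take $A=2C_0$. Since $\|R\|_\beta\le C\sigma^{3/2}$, the map $\Phi$ sends $\cS$ into itself when $\sigma$ is small. It is continuous by Lemma~\ref{lem:transport} and dominated convergence.

The function $k=\Phi f-R$ is a decaying mild solution of $k'=Lk-(K*R+W[f])\cdot\na\bo$. This is \eqref{eq:lin} for the field $K*\Phi f+W[f]$, so
\begin{equation}
\Phi f=\FF[V]-\FF_0[V]+\FF_0\big[K*\Phi f+W[f]\big].
\label{eq:Phi}
\end{equation}
Each term on the right is bounded in $C^1$ uniformly in $f$ and solves a transport equation, so it is uniformly Lipschitz in $(t,x)$. Hence $\Phi(\cS)$ is relatively compact. The set $\cS$ is closed and convex, and the Schauder--Tychonoff theorem gives a fixed point $f$. By \eqref{eq:Phi}, $f=\FF[V]$, which implies \eqref{eq:core}. The integral of $f$ is conserved and tends to zero, so it vanishes.

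Finally, suppose that $\|f(t)\|_{C^{n+1/2}}\le Ce^{-\beta t}$, which we know for $n=0$. Schauder estimates for $K*f$ and interior estimates for $W[f]$ give $\|V(t)\|_{C^{n+3/2}(D)}\le Ce^{-\beta t}$. By Lemma~\ref{lem:transport} the same bound holds for $f=\FF[V]$. Induction on $n$ completes the proof.\qed

\section{Exponential growth on the cylinder}
\label{sec:cylinder}

We first define the incoming stream. For $0<p<p_0$, with $p_0<1/2$ small, let $\Gamma_p(s)$ be the orbit of $\bu$ in $\{\bp=-p\}$ which starts on $\{x_1=0\}$ near $\Gamma_0(0)$. It comes from $x_1=-\infty$ just above the axis, passes along the outer side of $\Gamma_0$, and follows the axis to $x_1=+\infty$. The map $(p,s)\mapsto\Gamma_p(s)$ is a smooth chart with $dx=dp\,ds$. Since $\bu-e_1$ and its derivatives decay exponentially, $s-x_1$ and all derivatives of $p$ and $s$ with respect to $x$ are bounded when $p$ ranges over a compact subinterval.

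Given $\chi\in C_c^\infty((0,p_0))$, let $H$ be the function on $\CC$ which is odd in $x_2$, satisfies
\[
H(\Gamma_p(s))=\chi(p)e^{\beta s},
\]
and vanishes off these orbits and their reflections. Then $|\na^nH|\le C_ne^{\beta x_1}$, and $e^{-\beta t}H$ is transported by $\bu$. Let $w_*=K*H$, which is harmonic on $U$, and let $k_*$ be as in \eqref{eq:S}. The linear response to the stream and its Melnikov integral are
\[
v_*=K*(H+k_*),\qquad M=\int_{\RR}e^{-\beta s}\,(v_*\cdot\na\bp)(\Gamma_0(s))\,ds .
\]
The integral converges because $|\na\bp(\Gamma_0(s))|\le Ce^{-\Lambda|s|}$.

\begin{lemma}[\bf Sign of the Melnikov integral]
\label{lem:melnikov}
The function $\chi$ can be chosen so that $M<0$.
\end{lemma}

We postpone the proof to Section~\ref{sec:melnikov} and fix such a $\chi$. Five parameters remain. They are chosen in the order
\[
\rho,\quad\delta,\quad\ell^{-1},\quad\sigma,\quad\eps,
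\]
each sufficiently small in terms of the preceding ones. A constant $C$ depends on none of them. A constant such as $C_\ell$ may depend on the indicated parameter and on those before it. In this section and the next, $|\cdot|$ is the maximum norm on $\RR^2$, or the associated matrix norm.

Put $r_0=\sigma^{3/4}$ and define the squares
\[
Q_0=P_-+[-r_0,r_0]^2,\qquad Q_\pm=P_\pm+[-\rho,\rho]^2,\qquad 2Q_\pm=P_\pm+[-2\rho,2\rho]^2 .
\]
We take $\rho$ so small that, with $p_1=\min\supp\chi$,
\begin{equation}
|\na\bu-\na\bu(P_\pm)|\le\frac\Lambda{10},\qquad|\alpha\pm\Lambda|\le\frac\Lambda{10},\qquad|\bp|<\frac{p_1}2\qquad\text{on }2Q_\pm .
\label{eq:box}
\end{equation}
Let $\vartheta\colon\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\varphi\in C_c^\infty((-1,1)^2)$ have zero integral, with $|\varphi|\le1$ and $\varphi=1$ on $\{0\}\times[-\frac12,\frac12]$. The initial stream and the initial spot are
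\[
h_0=\sigma\,\vartheta(x_1-\ell)H,\qquad g_0=\eps\,\varphi\Big(\frac{x-P_-}{r_0}\Big).
\]
For $f\in\cS$, let $q$ solve
\begin{equation}
\pa_tq+(\bu+v)\cdot\na q=0,\qquad v=K*(f+q),\qquad q(0)=h_0+g_0 .
\label{eq:outer}
\end{equation}
We write $q=h+g$, where $h$ and $g$ are the transports of $h_0$ and $g_0$. A \emph{path} is from now on a path of $\bu+v$.

\begin{theorem}[\bf The flow outside the cores]
\label{thm:outer}
For every $f\in\cS$, the solution $q$ vanishes on $U$, and $W[f]=K*q$ satisfies \eqref{eq:W}. For every $T\ge0$ there are two points of $Q_-$, at distance $4r_0e^{-\Lambda T/8}$ from each other, at which $q(T)$ takes the values $\eps$ and $0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $f\mapsto W[f]$ is continuous by Yudovich's theorem, so Theorem~\ref{thm:cores} applies. For the resulting $f$, equations \eqref{eq:core} and \eqref{eq:outer} show that $\omega=\bo+f+q$ solves \eqref{eq:frame}. Its initial value $\bo+f(0)+h_0+g_0$ is smooth, has zero integral, and decays exponentially with all its derivatives. By uniqueness $\omega$ is the classical solution. Since $\omega=q$ on $Q_-$, the lower bounds follow from the last statement of Theorem~\ref{thm:outer}.
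\end{proof}

We prove Theorem~\ref{thm:outer} by a continuity argument for the continuous function
\[
\EE(t)=\sup_{x\in\CC}\frac{|K*q(t,x)-\sigma e^{-\beta t}w_*(x)|}{\sigma e^{-\beta t}(1+e^{x_1/2})}.
\]
In the next three subsections we assume that $\EE\le\delta$ on $[0,T]$, and we consider only times $t\le T$. No constant depends on $T$ or $f$. By the definition of $\cS$ and \eqref{eq:K2}, the assumption gives
\begin{equation}
|v-\sigma e^{-\beta t}v_*|\le C\delta\sigma e^{-\beta t}(1+e^{x_1/2}),\qquad |v|\le C\sigma e^{-\beta t}(1+e^{x_1/2}).
\label{eq:v}
\end{equation}
Also $\|v\|_{L^\infty}\le C_\ell\sigma$ by \eqref{eq:K1}. Fix $\ell_0>x_*+1$ such that $\bu_1\ge3/4$ for $x_1\ge\ell_0$, and take $\ell>\ell_0$. Then every path satisfies
\begin{equation}
\dot x_1\ge\tfrac12\qquad\text{whenever }x_1\ge\ell_0 .
\label{eq:speed}
\end{equation}

\subsection{The estimate for the stream}

\begin{lemma}
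\label{lem:stream}
The function $h$ vanishes on $U\cup 2Q_-$, and
\[
|K*h-\sigma e^{-\beta t}w_*|\le\big(C_\ell\sigma+Ce^{-\ell/4}\big)\,\sigma e^{-\beta t}(1+e^{x_1/2}).
\]
\end{lemma}

\begin{proof}
Consider a path which at time $t$ is at a point $x$ with $x_1\le\ell$. By \eqref{eq:speed} it has been in $\{x_1\le\ell\}$ since time $0$, so by \eqref{eq:v} the integral of $|v|$ along it is at most $C_\ell\sigma$. Suppose that $h(t,x)$ or $H(x)$ is nonzero. Then one endpoint of the path is in $\supp H$. In the chart $(p,s)$, or in its reflection, $|\dot p|+|\dot s-1|\le C|v|$. Hence the path stays in the chart, and $p$ and $s-t$ change by at most $C_\ell\sigma$ along it. It follows that
\begin{equation}
|h-\sigma e^{-\beta t}H|\le C_\ell\sigma^2e^{\beta(x_1-t)}\qquad\text{for }x_1\le\ell,
\label{eq:hnear}
\end{equation}
and that $p_1/2\le|\bp|<1$ on $\supp h\cap\{x_1\le\ell\}$. The latter proves the first claim.

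By \eqref{eq:speed}, the quantity $|h|e^{\beta(t-2x_1)}$ does not increase along paths in $\{x_1\ge\ell_0\}$. It is at most $C\sigma$ there at time $0$, and by \eqref{eq:hnear} it is at most $C\sigma$ on $\{x_1=\ell_0\}$ at all times. Since $2\beta\le1/4$, we obtain
\[
|h|+\sigma e^{-\beta t}|H|\le C\sigma e^{\beta(2x_1-t)}\le Ce^{-\ell/4}\sigma e^{-\beta t}e^{x_1/2}\qquad\text{for }x_1\ge\ell .
\]
We combine this with \eqref{eq:hnear} and apply \eqref{eq:K2} with $\theta=\beta$ and $\theta=1/2$.
\end{proof}

\subsection{The escape estimate}
This is where the sign of $M$ is used.

\begin{lemma}
\label{lem:escape}
A path $x(t)$ starting in $Q_0$ does not enter $U$. If it first meets $\pa Q_-$ at time $t_1$, then for $t\ge t_1$
\[
|x(t)-P_-|\ge\frac\rho2,\qquad x_1(t)\ge\frac12\Big(t-\frac32t_1\Big)-C_\sigma .
\]
\end{lemma}

\begin{proof}
Initially $|\bp|\le Cr_0^2$. By \eqref{eq:paths} and \eqref{eq:v},
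\begin{equation}
|\bp(x(t))|\le C\sigma\qquad\text{as long as }x_1(t)\le\ell_0 .
\label{eq:psismall}
\end{equation}
Together with \eqref{eq:speed}, this proves the first claim. We now follow the path through three stages, stopping at time $T$ if it comes first.

\emph{Near $P_-$.} While the path is in $Q_-$, \eqref{eq:paths}, \eqref{eq:box} and \eqref{eq:v} give
\begin{equation}
|\xi(x(t))|\le Cr_0e^{-0.9\Lambda t}+C\sigma e^{-\beta t},\qquad |x_2(t)|\le Cr_0e^{1.1\Lambda t}.
\label{eq:front}
\end{equation}
On the vertical sides of $Q_-$ we have $|\xi|\ge\Lambda\rho/2$, so the path leaves through a horizontal side. The fields $\bu$ and $v_*$ are symmetric under reflection in the axis, so we may assume that $x_2(t_1)=\rho$. Put $\sigma_1=\sigma e^{-\beta t_1}$. The second bound in \eqref{eq:front} gives $e^{-0.55\Lambda t_1}\le C_\rho r_0^{1/2}$, and therefore
\[
r_0e^{-0.9\Lambda t_1}\le C_\rho\sigma^{9/8}e^{-\beta t_1}\le\sigma_1 .
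\]
Thus $|\xi(x(t_1))|\le C\sigma_1$. Let $\Gamma_0(\pm s_\rho)$ be the points where $\Gamma_0$ crosses the top sides of $Q_\pm$, so that $e^{-\Lambda s_\rho}$ is comparable to $\rho$. Since $\xi=0$ on $\Gamma_0$, we have shown that
\[
|x(t_1)-\Gamma_0(-s_\rho)|\le C\sigma_1,\qquad|\bp(x(t_1))|\le C\rho\sigma_1 .
\]

\emph{Along $\Gamma_0$.} Let $t_2=t_1+2s_\rho$. By Gronwall's inequality, on $[t_1,t_2]$ the path stays within $C_\rho\sigma_1$ of $\Gamma_0(t-t_1-s_\rho)$. Integrating the last equation in \eqref{eq:paths} and using \eqref{eq:v}, we get
\[
\frac{\bp(x(t_2))}{\sigma_1}\le C\rho+e^{-\beta s_\rho}\int_{-s_\rho}^{s_\rho}e^{-\beta s}(v_*\cdot\na\bp)(\Gamma_0(s))\,ds+C_\rho(\delta+\sigma).
\]
As $\rho\to0$, the integral tends to $M<0$, while $e^{-\beta s_\rho}$ is comparable to $\rho^{\beta/\Lambda}$, which is much larger than $\rho^{1/2}$. If $\rho$, and then $\delta$ and $\sigma$, are small, the right side is at most $-2\rho^{1/2}$. As $0<x_2(t_2)<2\rho$, we conclude that
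\[
\xi(x(t_2))\ge\rho^{-1/2}\sigma_1 .
\]

\emph{Near $P_+$.} At time $t_2$ the path is in the interior of $2Q_+$. While it remains there, $\dot\xi\ge0.9\Lambda\xi-C\sigma_1$. For small $\rho$, the lower bound on $\xi(x(t_2))$ then implies $\dot\xi\ge\Lambda\xi/2$. Also $|x_2|$ decreases whenever it exceeds $C\sigma$. So the path leaves $2Q_+$ through the right side, at a time
\[
t_3\le t_2+\frac2\Lambda\log\frac1{\sigma_1}+C\le\frac32t_1+C_\sigma .
\]
On that side $\xi\ge\Lambda\rho$, so $|x_2(t_3)|\le C_\rho\sigma$ by \eqref{eq:psismall}. The path therefore follows the axis, on which $\bu_1>0$, and reaches $\{x_1=\ell_0\}$ after a further time at most $C_\rho$. From then on \eqref{eq:speed} applies. At no time after $t_1$ has the path come within $\rho/2$ of $P_-$.
\end{proof}

\subsection{The estimate for the spot}
We now show that the spot does not destroy the hyperbolicity at $P_-$. Let
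\[
m(t)=2r_0e^{-\Lambda t/8},
\]
and let $Z(t)$ be the set of positions at time $t$ of the paths from $Q_0$ which have not yet met $\pa Q_-$.

\begin{lemma}
\label{lem:spot}
The area of $Z(t)$ is at most $Ce^{-\Lambda t/5}$. There is a point $y_T$ with $|y_T-P_-|\le\rho/8$ such that $g(T,y_T)=\eps$ and $g(T,y_T+2m(T)e_1)=0$.
\end{lemma}

\begin{proof}
Consider the paths starting at $P_-+se_2$ with $|s|\le r_0/2$, stopped when they meet $\pa Q_-$. By \eqref{eq:front} they can only meet the horizontal sides. Since $r_0\gg\sigma$, \eqref{eq:paths} shows that $|x_2|$ increases strictly in $Q_-$ whenever $|x_2|\ge r_0/2$. Hence the height of the stopped path at time $T$ is continuous in $s$, and has opposite signs at $s=\pm r_0/2$. Let $y(t)$ be a path for which this height is zero. Then $|y_2|\le r_0/2$ on $[0,T]$, and \eqref{eq:front} gives $|y(t)-P_-|\le Cr_0\le\rho/8$.

We claim that on $[0,T]$
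\begin{equation}
|K*g(t,x)-K*g(t,y(t))|\le\frac\Lambda{10}\max\{|x-y(t)|,m(t)\}\qquad\text{for all }x\in Q_- .
\label{eq:inner}
\end{equation}
By continuity, it suffices to assume \eqref{eq:inner} on $[0,t)$ and to prove it at time $t$ with $C_\rho\eps$ in place of $\Lambda/10$.

By Lemma~\ref{lem:stream}, the field $K*(f+h)$ is harmonic on $2Q_-$, so its gradient on $Q_-$ is at most $C_\ell\sigma\le\Lambda/10$. Let $x(\cdot)$ be a path from $Q_0$, and put $z=x-y$. Until $x$ meets $\pa Q_-$, \eqref{eq:box} and \eqref{eq:inner} give
\[
|\dot z_1+\Lambda z_1|\le\frac\Lambda2\max\{|z|,m\},\qquad|\dot z_2-\Lambda z_2|\le\frac\Lambda2\max\{|z|,m\}.
\]
Initially $|z|<m$. When $|z_1|=\max\{|z_2|,m\}$, the quantity $|z_1|$ decreases at exponential rate at least $\Lambda/2$, which is faster than $m$. When $|z_2|\ge\max\{|z_1|,m\}$, the quantity $|z_2|$ increases at exponential rate at least $\Lambda/2$. Therefore
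\begin{equation}
|z_1|\le\max\{|z_2|,m\}
\label{eq:cone}
\end{equation}
throughout, and once $|z|$ reaches $m$ it grows at exponential rate at least $\Lambda/2$.

Let $r\ge m(t)$, and define $\tau\ge0$ by $r=m(t)e^{5\Lambda\tau/8}=m(t-\tau)e^{\Lambda\tau/2}$. If $\tau\le t$, a path ending in $Z(t)$ with $|z(t)|<r$ must have had $|z(t-\tau)|<m(t-\tau)$. Since the flow preserves area, such paths fill an area at most $4m(t-\tau)^2$. If $\tau>t$, this number exceeds the area of $Q_0$. In both cases
\begin{equation}
\operatorname{area}\big(Z(t)\cap\{|x-y(t)|<r\}\big)\le4\,m(t)^{8/5}r^{2/5}.
\label{eq:area}
\end{equation}

Now take $x\in Q_-$ and $r=\max\{|x-y(t)|,m(t)\}$. We split $Z(t)$ into the part within $2r$ of $y(t)$ and dyadic shells around it. By \eqref{eq:area}, the velocity induced by $g1_{Z(t)}$ at either $x$ or $y(t)$ is at most
\[
C\eps r+C\eps\sum_{j\ge1}\frac{m(t)^{8/5}(2^jr)^{2/5}}{2^jr}\le C\eps r .
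\]
By Lemma~\ref{lem:escape}, the rest of $g$ is at distance at least $\rho/2$ from $P_-$. Its velocity is bounded by $C\eps$, and has gradient at most $C_\rho\eps$ within $\rho/4$ of $P_-$. It thus contributes at most $C_\rho\eps|x-y(t)|$ to the left side of \eqref{eq:inner}. This proves the claim.

Consequently \eqref{eq:cone} and \eqref{eq:area} hold on all of $[0,T]$. The area bound in the lemma is \eqref{eq:area} with $r=2\rho$. Take $y_T=y(T)$, so that $g(T,y_T)=g_0(y(0))=\eps$. The point $y_T+2m(T)e_1$ is not in $Z(T)$, by \eqref{eq:cone}, and it is within $\rho/4$ of $P_-$. By Lemma~\ref{lem:escape} it is not on any path from $Q_0$, so $g$ vanishes there.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:outer}}
Assume that $\EE\le\delta$ on $[0,T]$, and let $t\le T$. By Lemma~\ref{lem:spot}, the paths from $Q_0$ which have not met $\pa Q_-$ by time $t/2$ fill an area at most $Ce^{-\Lambda t/10}$. By Lemma~\ref{lem:escape}, all the others lie in $\{x_1\ge t/8-C_\sigma\}$ at time $t$, and there $|g|\le C_\sigma\eps e^{x_1/2-t/16}$. From \eqref{eq:K1}, \eqref{eq:K2} and \eqref{eq:beta} we get
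\[
|K*g|\le C\eps e^{-\Lambda t/20}+C_\sigma\eps e^{x_1/2-t/16}\le C_\sigma\eps e^{-\beta t}(1+e^{x_1/2}).
\]
Together with Lemma~\ref{lem:stream}, and by the order in which the parameters are chosen, this gives
\[
\EE(t)\le Ce^{-\ell/4}+C_\ell\sigma+C_\sigma\eps\le\frac\delta3 .
\]
At $t=0$ the same bound follows directly from the definitions of $h_0$ and $g_0$. Hence $\EE\le\delta/3$ for all time, and the three lemmas hold for every $T$. Since $1+e^{x_1/2}\le3$ on $U$, we obtain \eqref{eq:W}. Lemmas~\ref{lem:stream} and~\ref{lem:escape} show that $q=0$ on $U$. The two points are those of Lemma~\ref{lem:spot}, because $h=0$ on $Q_-$.\qed

\subsection{The proof of Lemma~\ref{lem:melnikov}}
\label{sec:melnikov}
The operator $L$ commutes with $f\mapsto-f(x_1,-x_2)$, so $k_*$ is odd in $x_2$, like $H$. In the strip $\Sigma=\{0<x_2<\pi\}$ we therefore have $v_*=\na^\perp\phi$, where
\[
\phi(x)=-\int_\Sigma G_\Sigma(x,y)(H+k_*)(y)\,dy,\qquad
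G_\Sigma(x,y)=\frac1{4\pi}\log\Big(1+\frac{2\sin x_2\sin y_2}{\cosh(x_1-y_1)-\cos(x_2-y_2)}\Big)>0 .
\]
The function $\phi$ is $C^1$ and vanishes on the axis, and $v_*\cdot\na\bp=-\bu\cdot\na\phi$. Integrating by parts in $s$ gives
\[
M=-\beta\int_\RR e^{-\beta s}\phi(\Gamma_0(s))\,ds .
\]
Take $\chi\le0$ with integral $-1$. The part of $\phi$ due to $k_*$ is at most $C\|k_*\|_E\,x_2\le C\|w_*\|_{L^\infty(U)}x_2$ in absolute value. Thus, with $C$ independent of $\chi$,
\begin{equation}
M\le-\beta\int|\chi(p)|I(p)\,dp+C\|w_*\|_{L^\infty(U)},\qquad
I(p)=\iint e^{\beta(s'-s)}G_\Sigma(\Gamma_0(s),\Gamma_p(s'))\,ds\,ds' .
\label{eq:Mbound}
\end{equation}

If $|s-s'|\le1$, the points $\Gamma_0(s)$ and $\Gamma_0(s')$ have heights comparable to $e^{-\Lambda|s|}$, and their distance is at most $Ce^{-\Lambda|s|}$. So $G_\Sigma(\Gamma_0(s),\Gamma_0(s'))$ is bounded below by a positive constant on the infinite band $|s-s'|\le1$, and $I(0)=\infty$. By Fatou's lemma, $I(p)\to\infty$ as $p\to0$.

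It remains to bound $w_*$ on $U$ independently of $\chi$. For $x\in U\cap\Sigma$ and $y=\Gamma_p(s)$ we have $|\na_xG_\Sigma(x,y)|\le Cy_2e^{-|y_1|}$. It therefore suffices to bound
\[
\int_\RR e^{\beta s}\,y_2e^{-|y_1|}\,ds,\qquad y=\Gamma_p(s),
\]
uniformly in $p$. The range $s\le0$ contributes at most $\pi/\beta$. For $s\ge0$ we use
\[
\frac d{ds}\log\big(y_2e^{-y_1}\big)=\alpha-\bu_1 .
\]
The right side is bounded, equals $-\Lambda$ at $P_+$, and tends to $-1$ as $x_1\to\infty$. It is thus less than $-2\beta$ in a fixed neighborhood of $P_+$ and for large $x_1$. The forward orbit spends a bounded time outside these two regions, uniformly in $p$. Hence $y_2e^{-y_1}\le Ce^{-2\beta s}$ for $s\ge0$, and the integral is uniformly bounded. By \eqref{eq:Mbound}, $M<0$ once $\chi$ is supported close enough to $p=0$.\qed

\section{Nearly exponential growth in the plane}
\label{sec:plane}

In the plane the influence of the wake decays only algebraically, and we use Theorem~\ref{thm:cores} on long finite intervals.

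\begin{proposition}
\label{prop:finite}
For all large $T$ there is $\omega_0^T\in C_c^\infty(\RR^2)$, of zero integral, whose solution satisfies $\|\na\omega(T)\|_{L^\infty}>e^{\Lambda T/4}$. The functions $\omega_0^T$ are supported in a fixed ball and are bounded in each $C^n$ uniformly in $T$.
\end{proposition}

\begin{proof}
Take $w_*=0$ and $\delta=1$ in Theorem~\ref{thm:cores}. Fix a small $\rho$, so that the first two bounds in \eqref{eq:box} hold, and then a small $\sigma$. Fix $\varphi\in C_c^\infty(\{|\bp|<1/2\})$ with zero integral and with $\na\varphi=e_1$ on $Q_-$. Let $\eps=e^{-2\beta T}$. For $f\in\cS$, let $g$ solve
\[
\pa_tg+(\bu+v)\cdot\na g=0,\qquad v=K*(f+g),\qquad g(0)=\eps\varphi .
\]
Put $N(t)=\log(2+\|\na g(t)\|_{L^\infty}/\eps)$. The standard logarithmic estimate for the Biot--Savart law gives $\|K*g\|_{C^1}\le C\eps N$, and hence $N(t)\le C+C\int_0^t(1+\eps N)\,ds$. For large $T$ it follows that $N\le CT$ on $[0,T+1]$. On this interval, therefore,
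\[
\|K*g(t)\|_{C^1}\le CTe^{-2\beta T}\le\sigma e^{-\beta t},\qquad\|v(t)\|_{C^1}\le C\sigma e^{-\beta t}.
\]
In particular $\bp$ changes by at most $C\sigma$ along paths, so $g=0$ on $U$. Theorem~\ref{thm:cores} applies to $W[f]=\vartheta(t-T)K*g$. For the resulting $f$, the function $\omega=\bo+f+g$ solves \eqref{eq:frame} on $[0,T]$, and its initial value has the stated support, integral and bounds.

The first paragraph of the proof of Lemma~\ref{lem:spot} uses only the bound $|v|\le C\sigma e^{-\beta t}$ on $Q_-$. It provides a path $y(t)$ which stays in $Q_-$ on $[0,T]$. Along this path $n=\na\omega$ solves $\dot n=-(\na\bu+\na v)^Tn$ with $n(0)=\eps e_1$, so that
\[
|\dot n_1-\Lambda n_1|\le\frac\Lambda2|n|,\qquad|\dot n_2+\Lambda n_2|\le\frac\Lambda2|n| .
\]
The cone $|n_2|\le n_1$ is invariant, and $n_1(T)\ge\eps e^{\Lambda T/2}>e^{\Lambda T/4}$ by \eqref{eq:beta}.
\end{proof}

We conclude with a Baire argument, as in~\cite{AS}, placing the perturbations far away, as in~\cite{BL}.

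\begin{proof}[Proof of Theorem~\ref{thm:plane}]
We use the following stability property. If a sequence in $\mathcal X$ is bounded in $L^1\cap L^\infty$ and converges locally uniformly to $\omega_0\in\mathcal X$, then the solutions converge pointwise to the solution with datum $\omega_0$. Indeed, the velocities are uniformly bounded and log-Lipschitz, so the flows and their inverses converge locally uniformly along subsequences. Vorticity at distance more than $r$ induces a velocity at most $C/r$. Every limit is therefore a Yudovich solution with datum $\omega_0$, and this solution is unique.

Let $\mathcal O_j\subset\mathcal X$ be the set of data such that $\|\na\omega(t)\|_{L^\infty}>je^{\varrho(t)}$ for some $t\ge j$. Such an inequality is witnessed by a difference quotient at two points, so $\mathcal O_j$ is open.

To prove density, let $\omega_0\in\mathcal X$. The family $\omega_0^T$ and all its translates form a bounded subset of $\mathcal X$. Given a neighborhood of $\omega_0$, we can thus fix $\kappa>0$ so that
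\[
\omega_0+\kappa\,\omega_0^T(\cdot-z)
\]
lies in it for all large $T$ and all $z\in\RR^2$. By scaling, the solution with datum $\kappa\omega_0^T$ has gradient larger than $\kappa e^{\Lambda\kappa t/4}$ at time $t=T/\kappa$. As $\varrho(t)=o(t)$, we can choose $T$ so that $t\ge j$ and this number exceeds $je^{\varrho(t)}$. Now translate by $-z$ and let $|z|\to\infty$. The data converge locally uniformly to $\kappa\omega_0^T$, so by stability they belong to $\mathcal O_j$ for large $|z|$. Since $\mathcal O_j$ is translation invariant, it is dense. The set $\bigcap_j\mathcal O_j$ has the required properties.
\end{proof}

\appendix

\section{Construction of the vortex pair}
\label{sec:appendix}

Desingularization of point vortex pairs is classical; see for instance~\cite{Norbury,SVS}. We include a short proof of Proposition~\ref{prop:pair}, since we need $C^\infty$ cores and the geometry of the cylinder.

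\subsection{Point vortices}
Let $d=\pi/4$ on $\CC$ and $d=1$ on $\RR^2$, so that $4\pi\pa_2G(2de_2)=1$ in both cases. Set
\[
\psi^0(x)=4\pi\big(G(x+de_2)-G(x-de_2)\big)-x_2 .
\]
With $z=x_1+ix_2$, the complex velocity $u^0_1-iu^0_2$ of $u^0=\na^\perp\psi^0$ is
\[
\frac{\sqrt2\cosh z-3}{\sqrt2\cosh z-1}\quad\text{on }\CC,\qquad\qquad\frac{z^2-3}{z^2+1}\quad\text{on }\RR^2 .
\]
There are exactly two stagnation points $P_\pm$, and they have property (2). The upper unstable orbit of $P_-$ lies in $\{\psi^0=0\}$. It stays away from the vortices, and on $\CC$ from the line $x_2=\pi$. It is bounded, because $\psi^0<0$ above the axis outside a compact set. It must therefore end at a stagnation point, which is $P_+$, since the stable manifold of $P_-$ lies on the axis. In particular it crosses $\{x_1=0\}$, and does so transversally, since $u^0_2=0$ there. Let $U$ be the union of two small discs centered at $\pm de_2$ on which $|\psi^0|>2$.

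\subsection{Smooth cores}
Let $\Omega$ be a smooth, radial, nonincreasing function on $\RR^2$ with integral $4\pi$, constant on $B_{1/2}$ and zero outside $B_1$. Let $\Psi$ be the radial solution of $-\Delta\Psi=\Omega$ with $\Psi(0)=0$. Since $\Psi'<0$ for $r>0$, we can write $\Omega=F(\Psi)$, where $F$ is smooth and locally constant outside $[\Psi(1),\Psi(1/2)]$. For small $\kappa>0$ and $b\in C(\overline B_2)$, put
\[
N_\kappa b(y)=\int_{B_2}\Big(G\big(2de_2+\kappa(y-z^*)\big)-G\big(\kappa(y-z)\big)\Big)b(z)\,dz,\qquad z^*=(z_1,-z_2).
\]
Let $\Pi\phi=\phi-\phi(0)-y_2\pa_2\phi(0)$. We solve
\begin{equation}
\phi=\Pi N_\kappa F(\phi)
\label{eq:ift}
\end{equation}
among the functions in $C^1(\overline B_2)$ which are even in $y_1$. Up to a constant, the kernel of $N_\kappa$ is $-\frac1{2\pi}\log|y-z|$ plus a smooth function of $(\kappa y,\kappa z)$. Hence the compact operators $\Pi N_\kappa\colon C\to C^1$ extend continuously in norm to $\kappa=0$, where $N_0$ has kernel $-\frac1{2\pi}\log|y-z|$. For $\kappa=0$, the function $\Psi$ solves \eqref{eq:ift}.

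To apply the implicit function theorem we must show that $\phi=\Pi N_0(F'(\Psi)\phi)$ implies $\phi=0$. Extend such a $\phi$ to $\RR^2$ by this formula. Then $-\Delta\phi=F'(\Psi)\phi$, and $\phi$ and $\na\phi$ vanish at the origin. The angular modes $0$ and $1$ of $\phi$ are harmonic near the origin, so they vanish there, and hence everywhere by uniqueness for their radial equations. A mode $\phi_n$ with $n\ge2$ is $O(r^n)$ at the origin and $O(r^{-n})$ at infinity. Since $\Psi'$ solves the equation for the mode $1$, the quotient $\theta=\phi_n/\Psi'$ satisfies
\[
\big(r\Psi'^2\theta'\big)'=\frac{n^2-1}{r}\,\Psi'^2\theta,\qquad\theta(0)=\theta(\infty)=0 .
\]
The maximum principle gives $\theta=0$.

We obtain solutions $\phi_\kappa$ of \eqref{eq:ift} which tend to $\Psi$ in $C^1$. The functions $F(\phi_\kappa)$ are supported in $B_{3/2}$, and are smooth by elliptic regularity. Let $\omega_\kappa$ be the function which is odd in $x_2$, equals $-\kappa^{-2}F(\phi_\kappa(y))$ at $x=de_2+\kappa y$ for $y\in B_2$, and vanishes elsewhere above the axis. Equation \eqref{eq:ift} says that, for some number $c_\kappa$, the function $\psi_\kappa=G*\omega_\kappa-c_\kappa x_2$ differs from $\phi_\kappa(y)$ by a constant on this disc. Hence $\na^\perp\psi_\kappa\cdot\na\omega_\kappa=0$.

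The integral of $\omega_\kappa\pa_2\psi_\kappa$ over the upper core vanishes, because the integrand is a derivative of a compactly supported function. The self-interaction of the core contributes nothing to this integral, since $\na G$ is odd. It follows that $c_\kappa\to4\pi\pa_2G(2de_2)=1$.

Take $\bo=\omega_\kappa/c_\kappa$ with $\kappa$ small. Away from $\pm de_2$, the function $\bp$ is close to $\psi^0$ in $C^2$ on compact sets, and $\bu$ is uniformly close to $u^0$. Property (2) persists by the symmetries. The unstable orbit of $P_-$ still crosses $\{x_1=0\}$, and by evenness in $x_1$ it continues to $P_+$. This is (3). The function $\bp$ is superharmonic on the upper disc of $U$ and exceeds $1$ on its boundary, so $|\bp|\ge1$ on $U$. Finally, the radial derivative of $\phi_\kappa$ is negative on the annulus $\{\Psi(3/2)\le\phi_\kappa\le\Psi(1/4)\}$. Its image under $y\mapsto de_2+\kappa y$, together with the reflection of that image, is the set $D$ in (1).\qed

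\end{document}
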